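\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\def\pa{\partial}
\def\na{\nabla}
\def\De{\Delta}
\def\vt{\vartheta}
\def\ve{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}
\title[The sharp transition threshold for the 3D Couette flow]{The sharp transition threshold for the 3D Couette flow in the infinite channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
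\keywords{Couette flow, infinite channel, no-slip boundary condition, transition threshold}

\begin{abstract}
We study the 3D Navier--Stokes equations near the Couette flow in $\R\times[-1,1]\times\R$ and $\R\times[-1,1]\times\T$ with the no-slip boundary condition. Perturbations that are localized in the streamwise direction and have size $c\nu^{2/3}|\log\nu|^{-3}$ generate global solutions, which return to the Couette flow with inviscid damping and enhanced dissipation. The exponent $2/3$ is sharp: for every $\gamma<2/3$, a smooth compactly supported perturbation of size $\nu^\gamma$ can reach size one in a norm with only about half as many derivatives. Stability follows from pointwise Orr--Sommerfeld estimates and a fixed point argument in the frequency variables of $(t,x,z)$. The instability comes from a Kelvin--Helmholtz mechanism in the spanwise velocity.
\end{abstract}
\maketitle

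\section{Introduction}
Let $\G=\R$ or $\G=\T=\R/2\pi\mathbb Z$. In the channel $\Omega=\R\times(-1,1)\times\G$ we consider
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tV+V\cdot\na V-\nu\De V+\na P=0,\qquad \na\cdot V=0,\\
&V(t,x,\pm1,z)=(\pm1,0,0).
\end{aligned}\right.
\end{equation}
The Couette flow $(y,0,0)$ is spectrally stable for every viscosity $\nu>0$ \cite{Ro}, but finite disturbances trigger transition when $\nu$ is small. The transition threshold problem \cite{TTRD,BGM4} asks for the exponent $\gamma$ such that perturbations smaller than $\nu^\gamma$ in a given norm are stable, while larger ones need not be.

When the streamwise variable $x$ is periodic, the three-dimensional theory is well developed. Without walls, Bedrossian--Germain--Masmoudi obtained $\gamma\le1$ in Gevrey classes \cite{BGM1} and $\gamma\le3/2$ in Sobolev spaces \cite{BGM3}, and Wei--Zhang \cite{WZ1} reached $\gamma\le1$ in $H^2$. Chen--Wei--Zhang \cite{CWZ} proved $\gamma\le1$ in $\T\times[-1,1]\times\T$ with no-slip walls, and Chen--Yang--Yu \cite{CYY} treated $\T\times\R^2$. The exponent $1$ agrees with the formal analysis of Chapman \cite{Ch}. It reflects the lift-up effect, which amplifies $x$-independent perturbations by $\nu^{-1}$.

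For $x\in\R$, most results are two-dimensional. Arbon--Bedrossian \cite{AB} obtained $\gamma\le\frac12+$ with Navier boundary conditions, and Li--Liu--Zhao \cite{LLZ} obtained $\gamma\le\frac13+$ in the plane. In $\R\times[-1,1]$, Chen--Li--Miao proved $\gamma\le1/3$ for Navier-slip walls \cite{CLM1} and $\gamma\le1/2$ for no-slip walls \cite{CLM2}. These match the periodic results \cite{MZ,WZ2} and \cite{CLWZ}, respectively. The paper \cite{CLM1} presents the two-dimensional problem as a model for the physical one in $\R\times[-1,1]\times\R$. For the latter, the quantitative bounds we know of are the exponents $21/4$ and $4$ of \cite{KLH,LK}, which rest on resolvent bounds obtained partly by computation. For $\R\times[-1,1]\times\T$, Chen--Wei--Zhang \cite[Remark 4 after Theorem 1.1]{CWZ} conjectured that the threshold is strictly less than $1$.

We show that in both channels the threshold for streamwise localized perturbations is $2/3$.

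The perturbation $u=V-(y,0,0)$ satisfies
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\pa_tu+y\pa_xu+u_2e_1-\nu\De u+\na P=-u\cdot\na u,\qquad\na\cdot u=0,\\
&u|_{y=\pm1}=0,\qquad u|_{t=0}=u^{in}.
\end{aligned}\right.
\end{equation}
Let $\hat u(k,y,l)$ be the Fourier transform in $(x,z)$ and $N=1+(k^2+l^2)^{1/2}$. When $\G=\T$, integrals in $l$ are sums. We write $u^{in}\in X^M$ if
\[
\fa(l):=\sup_{k,y}\,N^M\big(|\hat u^{in}|+N^{-1}|\pa_y\hat u^{in}|\big)
\]
belongs to $L^1\cap L^2$, and we measure its size by $\|u^{in}\|_{X^M}=\int\fa(l)\,dl$. The supremum in $k$ expresses localization in $x$, like the $L^1_x$ hypothesis of \cite{CLM1}. Solutions are measured by
\[
\|u\|_{Z^j}=\sum_{i\le j}\Big(\|\pa_z^iu\|_{L^\infty}+\nu^{1/2}\|\pa_z^iu\|_{L^\infty_zL^2_{x,y}}\Big).
\]

\begin{theorem}\label{T1}
Let $M\ge10$ be an integer and $0<\nu\le1/2$. There are constants $c_0,c_*,C>0$, independent of $\nu$, with the following property. If $u^{in}\in X^M$ is divergence free, vanishes at $y=\pm1$, and
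\[
E_0:=\|u^{in}\|_{X^M}\le c_*\,\nu^{2/3}|\log\nu|^{-3},
\]
then \eqref{pert} has a unique Leray--Hopf solution. It is smooth for $t>0$ and satisfies the stability estimate
\begin{equation}\label{stab}
\|u(t)\|_{Z^{M-3}}\le C|\log\nu|^3e^{-c_0\nu t}E_0,\qquad t\ge0,
\end{equation}
and the inviscid damping and enhanced dissipation estimates
\begin{equation}\label{damp}
\|e^{c_0\nu t}u_2\|_{L^\infty_zL^2_{t,x,y}}+\nu^{1/6}\|e^{c_0\nu t}\pa_xu\|_{L^\infty_zL^2_{t,x,y}}\le C|\log\nu|^{3/2}E_0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Let $\gamma<2/3$ and $1/2<\theta<1$. For every integer $M\ge M_0(\theta)$ and all sufficiently small $\nu$, there is a divergence-free $u^{in}\in C_c^\infty(\Omega)$ with
\[
\sum_{i\le M}\|\pa_y^iu^{in}\|_{X^M}\le\nu^\gamma
\]
such that every Leray--Hopf solution of \eqref{pert} satisfies
\[
\sup_{0\le t\le\nu^{-1/3}}\|u(t)\|_{Z^{\lfloor\theta M\rfloor}}>1 .
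\]
\end{theorem}

\begin{remark}
Since $\fa(l)\lesssim(1+|l|)^{-2}\|u^{in}\|_{W^{M+3,1}}$, Theorem \ref{T1} applies when $\|u^{in}\|_{W^{13,1}}\ll\nu^{2/3}|\log\nu|^{-3}$. No moment condition and no separation from the walls is needed. For $\G=\T$ this confirms the conjecture of \cite{CWZ} for streamwise localized data. We do not treat data that are only small in $H^s$, and we do not claim that the power of the logarithm is optimal.
\end{remark}

\begin{remark}
The instability in Theorem \ref{T2} is norm inflation, caused by the growth of small spanwise scales. It shows that above the threshold \eqref{stab} fails by a power of $\nu$, even if almost half of the derivatives are given up. It does not assert that the flow becomes turbulent. For $\G=\R$ the data have a very wide support in $z$, so sharpness refers to the norms $X^M$ and not to $W^{M,1}$.
\end{remark}

The exponent has a simple explanation. For localized data of size $\epsilon$, lift-up lengthens a streak instead of amplifying it, as Landahl observed \cite{La}. Meanwhile the shear stretches the perturbation into a sheet of thickness $1/t$, across which $\pa_yu_3\sim\epsilon t$. This lasts until $t\sim\nu^{-1/3}$, so the accumulated strain is $\epsilon\nu^{-2/3}$. The same size limits the finite-time description of streaks in \cite{BGM2}. The proofs rest on three ideas.
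\begin{itemize}
\item We take the Fourier transform in $(t,x,z)$ and estimate the solution pointwise in $(\tau,k,l,y)$. The quantity $\tau+ky$, which measures the distance to the critical layer, is additive under convolution. Weights built from it pass through the nonlinearity at the cost of a logarithm. No quasi-linear decomposition or change of coordinates is needed.
\item We prove pointwise bounds for the no-slip Orr--Sommerfeld equation that are uniform in all wave numbers. The lift-up factor is essentially $(|k|+\nu)^{-1}$, and its integral in $k$ costs one more logarithm.
\item For the instability we perturb an exact solution $(y,0,W(t,x,y))$. We test the equation against a localized growing solution of the adjoint problem. This avoids any upper bound for the full linearized flow around $W$.
\end{itemize}
The Laplace transform in time was used for threshold problems in \cite{KLH,LK}, and pointwise Fourier norms for Navier--Stokes go back to \cite{LS,CK}. The multiplier in Lemma \ref{Lairy} and the splitting into a particular solution and two boundary correctors follow \cite{CLWZ,CWZ}. The three-term recursion in Section \ref{S4} is a time-dependent version of that of Meshalkin--Sinai \cite{MS}. Besides standard Navier--Stokes theory, we use only the two results of Romanov stated in Lemma \ref{LR}.

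\medskip
\noindent{\bf Notations.} We set $I=(-1,1)$. For functions of $y$, $\|\cdot\|$ is the norm of $L^\infty(I)$ and $\|\cdot\|_2$ that of $L^2(I)$. The constants in $\lesssim$ and $\approx$ do not depend on $\nu$ or on the frequencies, but may depend on $M$. The symbol $c_1$ denotes a small absolute constant that may change from line to line.

\section{A priori estimates}\label{S2}
Fix $\xi=(k,l)\ne0$, $\tau\in\R$ and $c\in[0,1]$. Put
\[
\eta=|\xi|,\quad N=1+\eta,\quad\kappa=|k|+\nu N^3,\quad\mu=(\kappa/\nu)^{1/3},\quad\beta=k/\nu,\quad L=\log(2+\mu/N),
\]
and define the functions of $y$
\[
\sigma=(\tau+ky)/\nu,\qquad m=(\mu^2+|\sigma|)^{1/2},\qquad n=(\mu^3/N+|\sigma|)^{1/2}.
\]
We write $m_\pm=m(\pm1)$. Note that $|\beta|\le\mu^3$, and that $|\beta|\ge\mu^3/2$ if $\mu\ge2N$. Moreover,
\begin{gather}
N\le\mu\le m\le n,\qquad Nn^2\le\mu m^2,\qquad \mu/N\le2\nu^{-1/3},\qquad L\lesssim\min\{\mu/N,|\log\nu|\},\label{sc}\\
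m^2(y)\le m^2(y')(1+\mu|y-y'|),\qquad n^2(y)\le n^2(y')(1+N|y-y'|).\label{slow}
\end{gather}
Since $\sigma$ is affine, $|\sigma|\ge|\sigma(y)|/2$ on at least a third of any interval with endpoint $y$. Hence
\begin{equation}\label{dist}
d(y,y'):=\Big|\int_y^{y'}m\Big|\gtrsim m(y)|y-y'|.
\end{equation}

\subsection{The Airy operator}
Let $\De_\eta=\pa_y^2-\eta^2$ and $\cA=-\De_\eta-c+i\sigma$. By the Poincar\'e inequality, $\cA$ has a Dirichlet inverse $\cR$. Let $W_\pm$ solve $\cA W_\pm=0$ with $W_\pm(\pm1)=1$ and $W_\pm(\mp1)=0$.

\begin{lemma}\label{Lairy}
For $0\le\alpha\le4$,
\begin{gather}
\|m^{\alpha+2}\cR f\|+\|m^{\alpha+1}(\cR f)'\|\lesssim\|m^\alpha f\|,\qquad\|m^2\cR(g')\|\lesssim\|mg\|,\label{airy}\\
|W_\pm(y)|\lesssim e^{-c_1m_\pm(1\mp y)}.\label{W}
\end{gather}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Coercivity. For $w\in H_0^1(I)$ and $\ve>0$,
\begin{equation}\label{unc}
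\mu^2\|w\|_2^2\le\ve\|mw\|_2^2+C_\ve\big(\|w'\|_2^2+\eta^2\|w\|_2^2\big).
\end{equation}
If $\mu\le2N$, this is the Poincar\'e inequality. Otherwise $\{m<A\mu\}$ has length at most $4A^2/\mu$. On this set we use $\|w\|^2\le2\|w\|_2\|w'\|_2$, and then take $A$ large.

Let $\chi=\sigma/m^2$. Then $|\chi|\le1$, $|\chi'|\le\mu$ and $\sigma\chi\ge m^2-2\mu^2$. Therefore
\[
\re\int\cA w\,(K-i\chi)\bar w\ge\frac K2\big(\|w'\|_2^2+\eta^2\|w\|_2^2\big)+\|mw\|_2^2-2\mu^2\|w\|_2^2-\mu\|w\|_2\|w'\|_2 .
\]
By \eqref{unc}, the right side is $\gtrsim\|w'\|_2^2+\|mw\|_2^2$ for a large absolute constant $K$.

\textbf{Step 2.} Pointwise bounds. Let $\cA w=f+g'$ with $w\in H_0^1$. Fix $y_0$ and put $\varphi=-c_1d(\cdot,y_0)$, so that $|\varphi'|\le c_1m$. We test the equation with $(K-i\chi)e^{2\varphi}\bar w$ and apply Step 1 to $e^\varphi w$. For small $c_1$ the commutator terms are absorbed, and
\[
\|e^\varphi w'\|_2+\|e^\varphi mw\|_2\lesssim\|e^\varphi f/m\|_2+\|e^\varphi g\|_2 .
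\]
The Sobolev inequality on an interval of length $1/m(y_0)$ containing $y_0$ gives
\begin{equation}\label{pt}
|w(y_0)|^2\lesssim\frac1{m(y_0)}\int_Ie^{-2c_1d(y,y_0)}\Big(\frac{|f|^2}{m^2}+|g|^2\Big)dy .
\end{equation}
By \eqref{slow}, the ratio $m(y)/m(y_0)$ and its inverse are at most $(1+d(y,y_0))^{1/2}$. By \eqref{dist}, $\int e^{-c_1d(y,y_0)}dy\lesssim1/m(y_0)$. This proves the bounds for $\cR f$ and $\cR(g')$. When $g=0$ we have $|w''|\lesssim m^2|w|+|f|$, and interpolation on the same interval bounds $w'$.

Finally, subtract from $W_\pm$ a cutoff that equals $1$ at $y=\pm1$ and is supported within $1/m_\pm$ of that wall. The difference solves a Dirichlet problem with $|f|\lesssim m_\pm^2$ and the same support. Then \eqref{pt} and \eqref{dist} give \eqref{W}.
\end{proof}

\subsection{The Orr--Sommerfeld equation}
The Dirichlet inverse $\De_\eta^{-1}$ has the kernel
\[
\Gamma(y,y')=-\frac{\sinh\eta(1+\min\{y,y'\})\,\sinh\eta(1-\max\{y,y'\})}{\eta\sinh2\eta}.
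\]
For $y\ne y'$ and $i,j\in\{0,1\}$,
\begin{equation}\label{green}
|\pa_y^i\pa_{y'}^j\Gamma|\lesssim N^{i+j-1}e^{-N|y-y'|}.
\end{equation}
In addition, $|\Gamma|\lesssim(1-y')e^{-N|y-y'|}$ everywhere, and $|\pa_y\Gamma|\lesssim N(1-y')e^{-N|y-y'|}$ for $y'>y$.

Define the boundary correctors $\Psi_\pm=m_\pm^{-1}\De_\eta^{-1}W_\pm$. The kernel bounds, \eqref{W} and symmetry give
\begin{equation}\label{Psi0}
|\Psi_\pm|\lesssim m_\pm^{-3}e^{-c_1N(1\mp y)},\qquad|\Psi_\pm'|\lesssim Nm_\pm^{-3}e^{-c_1N(1\mp y)}+m_\pm^{-2}e^{-c_1m_\pm(1\mp y)}.
\end{equation}
By \eqref{slow} and $Nn^2(\pm1)\le m_\pm^3$, it follows that
\begin{equation}\label{Psi}
\|Nn^2\Psi_\pm\|+\|m^2\Psi_\pm'\|\lesssim1 .
\end{equation}
In particular the matrix $E=\big(m_i^2\Psi_j'(i1)\big)_{i,j\in\{+,-\}}$ has bounded entries.

\begin{lemma}\label{Ldet}
There is an absolute constant $c_0\in(0,1/2]$ such that $|\det E|\ge c_0$ whenever $0\le c\le c_0$.
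\end{lemma}
\begin{proof}
The matrix depends only on $(\eta,\beta,\tau/\nu,c)$ and is continuous in these parameters, up to and including $\eta=0$. Suppose that $c\to0$ and $\det E\to0$ along a sequence.

If $m_+$ is bounded along a subsequence, we may assume that all the parameters converge. In the limit, a nonzero combination of $\Psi_\pm$ solves \eqref{eig} with $\re\lambda=0$. This contradicts Lemma \ref{LR}(i) if $\eta>0$ and Lemma \ref{Llong} if $\eta=0$.

Otherwise $m_+\to\infty$. Since $m_+^2\le3m_-^3$, also $m_-\to\infty$. By \eqref{Psi0}, $|\Psi_\pm'(\mp1)|\lesssim m_\pm^{-3}$, so the product of the off-diagonal entries is $O(1/m_+m_-)$. The first diagonal entry is
\[
E_{++}=m_+\int_IW_+(y)\frac{\sinh\eta(1+y)}{\sinh2\eta}\,dy .
\]
Set $y=1-Y/m_+$ and pass to a subsequence. By \eqref{W} and the equation, $W_+$ converges to an exponentially decaying solution of
\[
W''=(a^2+ib_0+ibY)W,\qquad W(0)=1,
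\]
with $a=\lim\eta/m_+$ and real $b_0,b$. By dominated convergence, $E_{++}\to\int_0^\infty We^{-aY}dY$, which is nonzero by Lemma \ref{Lhalf}. The same argument applies to $E_{--}$. This is a contradiction.
\end{proof}

From now on $c=c_0$.

\begin{proposition}\label{POS}
For $h_0,h_1,h_2\in L^\infty(I)$, the equation $\cA\De_\eta\psi=h_0+h_1'+h_2''$ has a unique solution $\psi\in H_0^2(I)$, and
\[
\|Nn^2\psi\|+\|m^2\psi'\|\lesssim\frac HN+\|mh_2\|,\qquad H:=L\|h_0\|+\mu\|h_1\|+\mu^2\|h_2\| .
\]
\end{proposition}
\begin{proof}
Uniqueness follows from $\det E\ne0$. Define
\[
\phi_2=\cR h_2,\qquad\phi_1=\cR h_1+2i\beta\cR^2h_2,\qquad\phi_0=\cR h_0+i\beta\cR^2h_1-2\beta^2\cR^3h_2 .
\]
Since $\cA\phi'=(\cA\phi)'-i\beta\phi$ and $\cA\phi''=(\cA\phi)''-2i\beta\phi'$, we have
\[
\cA(\phi_0+\phi_1'+\phi_2'')=h_0+h_1'+h_2''.
\]
Hence $\psi_p=\phi_2+\psi_1$, with $\psi_1=\De_\eta^{-1}(\phi_0+\eta^2\phi_2+\phi_1')$, solves the equation and vanishes at $y=\pm1$. Lemma \ref{Lairy} and $|\beta|\le\mu^3$ give
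\[
|\phi_2|\lesssim\frac H{\mu^2m^2},\quad|\phi_2'|\lesssim\frac{\|mh_2\|}{m^2},\quad|\phi_1|\lesssim\frac H{\mu m^2},\quad|\phi_0|\lesssim H\Big(\frac1{Lm^2}+\frac{\mu^2}{m^4}\Big).
\]
Integrate by parts in the term $\phi_1'$, and use \eqref{green}, $N/\mu\lesssim1/L$ and Lemma \ref{Lint}(i). We obtain
\[
N|\psi_1|+|\psi_1'|\lesssim|\phi_1|+\int_Ie^{-N|y-y'|}\big(|\phi_0|+N|\phi_1|+N^2|\phi_2|\big)dy'\lesssim\frac H{Nn^2},
\]
where the term $|\phi_1|$ is handled by $Nn^2\le\mu m^2$. The same inequality gives $N|\phi_2|\lesssim H/(Nn^2)$. Thus $\psi_p$ satisfies the claimed bound.

Finally, put $\psi=\psi_p-C_+\Psi_+-C_-\Psi_-$, where $E(C_+,C_-)^T=(m_+^2\psi_p'(1),m_-^2\psi_p'(-1))^T$. Then $\psi\in H_0^2$. Lemma \ref{Ldet} bounds $C_\pm$, and \eqref{Psi} completes the proof.
\end{proof}

\subsection{The linearized system}
We now consider
\begin{equation}\label{res}
\nu\cA u+u_2e_1+(ikP,P',ilP)=F,\qquad iku_1+u_2'+ilu_3=0,\qquad u(\pm1)=0 .
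\end{equation}
Let $q=\min\{1,\kappa\}$. We introduce the weights
\begin{gather*}
\vt_1=1+N/\kappa,\quad\vt_2=1,\quad\vt_3=q^{-1/3},\qquad\rho_1=\vt_1^{-1}+q^{1/3}|k|/\eta,\quad\rho_2=\rho_3=1,\\
d_1=d_3=\nu\mu^2,\qquad d_2=\kappa/N .
\end{gather*}
They satisfy
\begin{equation}\label{wt}
\vt_j\le\vt_1\le2/\nu,\qquad\vt_1^{-1}\le q,\qquad|k|/N\le2\vt_1^{-1},\qquad d_j\ge\nu\mu^2\ge\nu .
\end{equation}
For a vector $u$ and a force $F=f+g'$ we put
\[
[u]=\max_j\vt_j^{-1}\big\|(d_j+|\tau+ky|)u_j\big\|,\qquad\mathcal N_j(F)=\frac\mu N\|f_j\|+\Big\|\Big(m+\frac{\mu^2}N\Big)g_j\Big\| .
\]
Observe that $d_j+|\tau+ky|$ equals $\nu m^2$ for $j=1,3$ and $\nu n^2$ for $j=2$.

\begin{proposition}\label{Pres}
The solution $u\in H_0^1(I)$ of \eqref{res} with $F=f+g'$ satisfies
\begin{equation}\label{res1}
[u]\lesssim\sum_j\rho_j\mathcal N_j(F).
\end{equation}
If $g=0$, it also satisfies
\begin{equation}\label{res2}
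[u]\lesssim|\log\nu|\big(\|f\|+N^{-1}\|f'\|\big).
\end{equation}
\end{proposition}
\begin{proof}
Let $u_\parallel=(ku_1+lu_3)/\eta$ and $u_\perp=(lu_1-ku_3)/\eta$, and use the same notation for $F$. Then $u_2=-i\eta\psi$ and $u_\parallel=\psi'$ with $\psi\in H_0^2$, and
\[
\nu\cA\De_\eta\psi=F_\parallel'-i\eta F_2,\qquad\nu\cA u_\perp=F_\perp-\frac l\eta u_2 .
\]
Apply Proposition \ref{POS} with $\nu h_0=-i\eta f_2$, $\nu h_1=f_\parallel-i\eta g_2$ and $\nu h_2=g_\parallel$. By \eqref{sc},
\begin{equation}\label{par}
\nu\|Nn^2\psi\|+\nu\|m^2u_\parallel\|\lesssim B:=\frac{|k|}\eta\mathcal N_1+\mathcal N_2+\mathcal N_3 .
\end{equation}
Since $\nu Nn^2\ge\kappa$, we have $\|u_2\|\lesssim\eta B/\kappa$. Lemma \ref{Lairy} then gives
\[
\nu\|m^2u_\perp\|\lesssim\mathcal N_1+\mathcal N_3+|l|B/\kappa .
\]
Now $u_1=(ku_\parallel+lu_\perp)/\eta$, $u_3=(lu_\parallel-ku_\perp)/\eta$ and $|kl|\le\eta\kappa$. Therefore
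\[
\nu\|m^2u_1\|\lesssim\mathcal N_1+\vt_1(\mathcal N_2+\mathcal N_3),\qquad\nu\|n^2u_2\|\lesssim\frac\eta NB,\qquad\nu\|m^2u_3\|\lesssim B .
\]
Together with \eqref{wt}, this is \eqref{res1}.

If $g=0$, take instead $\nu h_0=f_\parallel'-i\eta f_2$ and $h_1=h_2=0$. Then \eqref{par} holds with $B=L(\|f\|+N^{-1}\|f'\|)$, and $\nu\|m^2u_\perp\|\lesssim\|f\|+|l|B/\kappa$. This gives \eqref{res2}.
\end{proof}

\section{The proof of Theorem \ref{T1}}
\subsection{The estimates for the linear equation}
For $u$ vanishing when $t<0$, let $\tilde u(\tau,\xi,y)$ be the Fourier transform of $e^{c_0\nu t}u$ in $(t,x,z)$. Define
\[
\fb_u(l)=\operatorname*{ess\,sup}_{\tau,k}N^M[\tilde u(\tau,\xi,\cdot)].
\]
Let $\mathcal Y$ be the space of such real vector fields with $\fb_u\in L^1\cap L^2$. For $\ve>0$ it is a Banach space with norm $\|\fb_u\|_{L^1}+\ve\|\fb_u\|_{L^2}$. Since $\fb_u\in L^{4/3}$, the Hausdorff--Young inequality gives $e^{c_0\nu t}u\in L^2\cap L^4(\R\times\Omega)$.

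Let $u_L$ solve the linear part of \eqref{pert} with data $u^{in}$. For $u,v\in\mathcal Y$, let $\mathcal B(u,v)$ solve it with zero data and force $F_j=-\sum_i\pa_i(u_iv_j)$. Both are energy solutions, because $u_iv_j\in L^2$.

For fixed $\xi\ne0$, the linearized operator is a bounded perturbation of the Stokes operator on $I$. It generates an analytic semigroup and has compact resolvent. It has no eigenvalue with real part $\ge-c_0\nu$. Indeed, the function $\psi$ of an eigenvector vanishes by Lemma \ref{LR}(i) and Lemma \ref{Ldet}, and then $u_\perp=0$ by the Poincar\'e inequality. Hence each Fourier mode of $e^{c_0\nu t}u_L$ and of $e^{c_0\nu t}\mathcal B(u,v)$ lies in $L^2_tH_0^1$. Their transforms solve \eqref{res} for almost every $(\tau,\xi)$, with right sides $\hat u^{in}$ and $\tilde F$, respectively. In particular, \eqref{res2} gives
\begin{equation}\label{lin}
\fb_{u_L}\lesssim|\log\nu|\,\fa .
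\end{equation}

\subsection{The estimate for the nonlinear term}
Let $\xi=\xi'+\xi''$. In this subsection primes indicate quantities evaluated at $\xi'$ and $\xi''$. Put
\[
N_0=\min\{N',N''\},\qquad q_+=\max\{q',q''\},\qquad q_-=\min\{q',q''\}.
\]
The cost of the derivative $\pa_i$ in the norms $\mathcal N_j$ is
\[
S_1=\mu|k|/N,\qquad S_2=m+\mu^2/N,\qquad S_3=\mu|l|/N .
\]

\begin{lemma}\label{Lker}
Let $i,j\in\{1,2,3\}$ and $D=d_i'+d_j''+|\tau+ky|$. Then $D\gtrsim\nu m^2$, and
\[
\frac{\rho_jS_i\,\vt_i'\vt_j''}{D}\lesssim\frac{\nu^{-2/3}N_0^8}{q_-}=\nu^{-2/3}N_0^8\frac{q_+}{q'q''}.
\]
\end{lemma}
\begin{proof}
We have $\kappa\lesssim\kappa'+\kappa''$, $q\lesssim q_+$ and $N',N''\le2N_0N$. If $N'=N_0$ then $\kappa'\le2N_0^3q'$, and similarly for $\xi''$. From $d_j\ge\nu\mu^2=\nu^{1/3}\kappa^{2/3}$ we get $D\gtrsim\nu m^2$ and $D\ge\nu^{1/3}q_+^{2/3}$. Hence
\begin{equation}\label{k1}
m/D\lesssim(\nu D)^{-1/2}\le\nu^{-2/3}q_+^{-1/3}.
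\end{equation}

\textbf{Step 1.} Comparison of the weights. We claim that
\begin{equation}\label{k2}
\vt_1''/\vt_1\lesssim N_0^4q_+/q'',\qquad\vt_1'/\vt_1\lesssim N_0^4q_+/q' .
\end{equation}
By symmetry it suffices to prove the first bound. If $N''=N_0$, use $\vt_1''\le2N_0/q''$ and $\vt_1^{-1}\le q$. If $N'=N_0$, then
\[
\frac{\vt_1''}{\vt_1}\le1+\frac{N''\kappa}{N\kappa''}\lesssim N_0\Big(1+\frac{\kappa'}{\kappa''}\Big)\lesssim N_0^4\frac{q_+}{q''}.
\]
Next we claim that
\begin{equation}\label{k3}
\rho_j\vt_j''\lesssim N_0^4\,q_+^{1/3}/q'',\qquad\frac{|l|}N\rho_j\vt_j''\lesssim N_0^4\,q_+^{2/3}/q''.
\end{equation}
For $j=2,3$ both follow from $\vt_j''\le(q'')^{-1/3}$. For $j=1$, \eqref{wt} gives $|l|\rho_1/N\lesssim\vt_1^{-1}$ always, and $\rho_1\lesssim\vt_1^{-1}$ when $\eta\ge1$. In these cases we use \eqref{k2}. When $\eta\le1$, we have $\rho_1\le2q^{1/3}$ and $\vt_1''\lesssim N_0/q''$. This proves \eqref{k3}.

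\textbf{Step 2.} The horizontal derivatives. For $i=1$, \eqref{wt} and \eqref{k2} give $S_1\vt_1'\lesssim mN_0^4q_+/q'$. We conclude by \eqref{k1} and the first bound in \eqref{k3}. For $i=3$, we have $S_3\le m|l|/N$ and $\vt_3'\le q_+^{2/3}/q'$. We conclude by \eqref{k1} and the second bound in \eqref{k3}.

\textbf{Step 3.} The normal derivative. For $i=2$, by \eqref{k3} it suffices to show
\[
S_2/D\lesssim\nu^{-2/3}N_0^3\,q_+^{2/3}/q' .
\]
The term $m/D$ is covered by \eqref{k1}. If $N\ge\nu^{-2/3}$, then $\mu^2/(ND)\lesssim1/(\nu N)\le\nu^{-1/3}$, which is enough. If $N\le\nu^{-2/3}$, then $\kappa\le2N^{3/2}$, and so $\kappa^{2/3}\lesssim Nq^{2/3}$. Since $D\ge\kappa'/N'$,
\[
\frac{\mu^2}{ND}\le\nu^{-2/3}\frac{\kappa^{2/3}N'}{N\kappa'} .
\]
If $N'=N_0$, the last fraction is $\lesssim N_0q_+^{2/3}/q'$. If $N''=N_0$, it is
\[
\lesssim N_0\frac{(\kappa')^{2/3}+N_0^2(q'')^{2/3}}{\kappa'}\lesssim N_0^3\frac{q_+^{2/3}}{q'}.\qedhere
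\]
\end{proof}

\begin{proposition}\label{Pbil}
For $u,v\in\mathcal Y$,
\begin{equation}\label{bil}
\fb_{\mathcal B(u,v)}\lesssim\nu^{-2/3}|\log\nu|^2\,\fb_u*\fb_v .
\end{equation}
Moreover, the force $F_j=-\sum_i\pa_i(u_iv_j)$ satisfies
\begin{equation}\label{crude}
N^M\mathcal N_j(\tilde F)\lesssim\nu^{-4}\big(\min_Im\big)^{-1/2}\,\fb_u*\fb_v(l).
\end{equation}
\end{proposition}
\begin{proof}
Let $\omega(D)=D^{-1}\log(2+D/\nu)$. Write
\[
e^{c_0\nu t}u_iv_j=\phi(\nu t)\,(e^{c_0\nu t}u_i)(e^{c_0\nu t}v_j),
\]
where $\phi$ is a Schwartz function equal to $e^{-c_0t}$ for $t\ge0$. At fixed $y$ we have $\tau+ky=(\tau'+k'y)+(\tau''+k''y)$, so the convolution in $\tau$ is bounded by Lemma \ref{Lint}(ii). The factor $\phi(\nu t)$ is harmless, since shifting $\tau$ by $\nu s$ changes $\omega(D)$ by a factor at most $C(1+|s|)^2$. Using $N^M\lesssim N_0^{-M}(N'N'')^M$, we obtain
\begin{equation}\label{conv}
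N^M|\widetilde{u_iv_j}|\lesssim\iint\fb_u(l')\fb_v(l'')\,N_0^{-M}\vt_i'\vt_j''\,\omega(D)\,dk'dl' .
\end{equation}

Since $D\gtrsim\nu m^2$, we have $\omega(D)\lesssim\nu^{-1}m^{-3/2}$. Also $S_i\vt_i'\vt_j''\lesssim\nu^{-7/3}m$. This proves \eqref{crude}.

If $D/\nu\le\nu^{-32}$, then $\omega(D)\lesssim|\log\nu|/D$. Otherwise $\omega(D)\lesssim\nu^{-1}(D/\nu)^{-7/8}\lesssim\nu^3m^{-3/2}$. In both cases Lemma \ref{Lker} gives
\[
\rho_jS_i\vt_i'\vt_j''\,\omega(D)\lesssim\nu^{-2/3}|\log\nu|\,N_0^8/q_- .
\]
Because $M\ge10$, what remains of the integral in $k'$ is bounded by
\[
\int_\R\Big(\frac1{(1+|k'|)^2}+\frac1{(1+|k''|)^2}\Big)\Big(1+\frac1{|k'|+\nu}+\frac1{|k''|+\nu}\Big)dk'\lesssim|\log\nu| .
\]
Now \eqref{bil} follows from \eqref{conv} and \eqref{res1}.
\end{proof}

\subsection{The proof of Theorem \ref{T1}}
\textbf{Step 1.} Existence. Choose $\ve$ with $\ve\|\fa\|_{L^2}\le E_0$. By \eqref{lin}, \eqref{bil} and Young's inequality,
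\[
\|u_L\|_{\mathcal Y}\lesssim|\log\nu|E_0,\qquad\|\mathcal B(u,v)\|_{\mathcal Y}\lesssim\nu^{-2/3}|\log\nu|^2\|u\|_{\mathcal Y}\|v\|_{\mathcal Y}.
\]
If $c_*$ is small, the contraction principle gives a solution of $u=u_L+\mathcal B(u,u)$ with $\|\fb_u\|_{L^1}\lesssim|\log\nu|E_0$. Since $u\in L^4_{t,x,y,z}$, it is a Leray--Hopf solution of \eqref{pert}.

\textbf{Step 2.} The proof of \eqref{stab}. Let $\fb=\fa+\fb_u+\fb_u*\fb_u$, so that $\|\fb\|_{L^1}\lesssim|\log\nu|E_0$. Put $v=u-e^{-t}u^{in}$ for $t>0$. Then $\tilde v$ solves \eqref{res}, with the nonlinear force plus
\[
\frac{(1-iky-\nu\eta^2)\hat u^{in}-\hat u_2^{in}e_1+\pa_y(\nu\pa_y\hat u^{in})}{1-c_0\nu+i\tau}.
\]
For $|\tau|\ge\tau_*:=\nu^{-24}N^2$ we have $m^2\approx|\tau|/\nu$ on $I$. In this range \eqref{res1} and \eqref{crude} give
\[
[\tilde v]\lesssim\nu^{-4}(N^2/|\tau|)^{1/4}N^{-M}\fb(l).
\]
For $|\tau|\le\tau_*$ we use $|\tilde u_j|\le\vt_jN^{-M}\fb(l)/(\nu+|\tau+ky|)$. Integration in $\tau$ yields
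\[
e^{c_0\nu t}|\hat u_j(t,\xi,y)|\lesssim\log(N/\nu)\,\vt_1N^{-M}\fb(l).
\]
Now $\vt_1\le N(1+(|k|+\nu)^{-1})$. Hence $N^{-5/2}\vt_1$ has norm $O(|\log\nu|)$ in $L^1_k$ and $O(\nu^{-1/2})$ in $L^2_k$, uniformly in $l$. This proves \eqref{stab}. In particular $u$ is bounded. By Serrin's regularity criterion and weak--strong uniqueness, it is smooth for $t>0$ and is the only Leray--Hopf solution.

\textbf{Step 3.} The proof of \eqref{damp}. Since $|k|\vt_j\le2N$,
\[
\int|\tilde u_2|^2d\tau\lesssim\frac{N^{1-2M}\fb(l)^2}{|k|+\nu},\qquad\int|k\tilde u|^2d\tau\lesssim\frac{N^{2-2M}\fb(l)^2}{\nu^{1/3}|k|^{2/3}} .
\]
The integrals in $k$ are $O(|\log\nu|\fb^2)$ and $O(\nu^{-1/3}\fb^2)$, respectively. Plancherel's formula in $(t,x)$ and Minkowski's inequality in $l$ give \eqref{damp}. \qed

\section{The proof of Theorem \ref{T2}}\label{S4}
We treat $\G=\T$ first. In this section $n$ is an integer index and $l$ is a fixed integer. We may assume $\gamma=2/3-\delta$ with $0<\delta\le1/3$. Put $\ve=\theta-1/2$ and $j=\lfloor\theta M\rfloor$. Let $S=S(\ve)$ be the constant of Lemma \ref{Lmodel} below, and set
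\[
l=\lceil\nu^{-1/3+\delta/4}\rceil,\quad h=\nu^{\delta/4},\quad T=Sl,\quad\Lambda=\frac{M\log l}{2\sqrt2\,S},\quad\epsilon=\frac\Lambda{l^2},\quad n_*=\lceil\Lambda^2\rceil .
\]
For small $\nu$ we have $T\le\nu^{-1/3}$, $\nu l^3\le8h^3$, $h^{-1}\le l$ and $\nu^{-1}\le l^4$. In powers $l^C$ and $\nu^{-C}$, the constant $C$ is absolute. Multiplicative constants depending on $M,\delta,\theta$ are absorbed by taking $\nu$ small. We write $O(\nu^\infty)$ for a quantity smaller than every power of $\nu$.

Let $X=x-ty$ and $s=t/l$. Apart from the boundary condition, $(y,0,W^0)$ with
\[
W^0=2\epsilon\,e^{-\nu(t+t^3/3)}\cos X
\]
is an exact solution of \eqref{NS}. The linearized operator at this flow is
\[
\cL w=\pa_tw+y\pa_xw+W^0\pa_zw+w_2e_1+(w\cdot\na W^0)e_3-\nu\De w .
\]

\subsection{The estimates for the model equation}
Let $\zeta=(\zeta_1,\zeta_2)\in\mathbb C^2$ with $|\zeta_1|,|\zeta_2|\le h^{1/2}$. We consider $w=\sum_{|n|\le n_*}w_n(t)\mathsf e_n$, where
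\[
\mathsf e_n=\exp\big(i(n+\zeta_1)X+il\zeta_2y+ilz\big).
\]
The wave vector of $\mathsf e_n$ is $K_n=(k_n,l\sigma_n,l)$, with $k_n=n+\zeta_1$ and $\sigma_n=\zeta_2-sk_n$. All dot products below are bilinear. The truncated linearized system is
\begin{equation}\label{gal}
(\cL w)_n\in\mathbb CK_n,\qquad K_n\cdot w_n=0,\qquad|n|\le n_* .
\end{equation}
Its unknowns are $Y_n=(a_n,b_n)=(w_{n,1}/l,w_{n,2})$, since $w_{n,3}$ is determined by the constraint. Put $\phi_n=a_n-sb_n$, $Q_n=K_n\cdot K_n/l^2$ and $\Lambda_s=\Lambda e^{-\nu(t+t^3/3)}$. The pressure $l^{-2}\sum P_n\mathsf e_n$ has Laplacian $-2\pa_xw_2-2\na W^0\cdot\pa_zw$ on the retained modes. Thus, with $'=d/ds$,
\begin{equation}\label{ode}
\left\{\begin{aligned}
a_n'&=-i\Lambda_s(a_{n-1}+a_{n+1})-b_n-ik_nl^{-2}P_n-\nu l^3Q_na_n,\\
b_n'&=-i\Lambda_s(b_{n-1}+b_{n+1})-i\sigma_nP_n-\nu l^3Q_nb_n,\\
Q_nP_n&=2ik_nb_n-2\Lambda_s(\phi_{n-1}-\phi_{n+1}).
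\end{aligned}\right.
\end{equation}
Let $\cU_\zeta(s,s')$ be the propagator of \eqref{ode} in $\ell^2$. It is holomorphic in $\zeta$.

\begin{lemma}\label{Lmodel}
There is $S=S(\ve)$ such that the following holds for small $\nu$. There are unit vectors $Y^0$ and $\Xi^S$, with $\Xi^S$ supported in $|n|\le1$, such that $\Xi(s,\zeta)=\cU_\zeta(S,s)^T\Xi^S$ satisfies
\[
|\Xi(0,0)\cdot Y^0|\ge l^{(1-\ve)M/2},\qquad|\Xi(s,\zeta)|\le G:=l^{(1+\ve)M/2},\qquad|\Xi_{\pm n_*}(s,\zeta)|=O(\nu^\infty),
\]
uniformly for $0\le s\le S$ and $|\zeta_1|,|\zeta_2|\le h^{1/2}$.
\end{lemma}
\begin{proof}
Consider the limit system obtained from \eqref{ode} by setting $\zeta=0$, $\nu=0$ and $l^{-2}=0$, with $\Lambda$ and $n_*$ unchanged. In it, $\sigma_n=-sn$ and $Q_n=1+s^2n^2$. On $[0,S]$ the generators of the two systems differ by a tridiagonal matrix of norm $O(h^{1/2}\Lambda^C)$. This error remains $o(1)$ after the changes of variables below. It is included in the terms $O(1)$.

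\textbf{Step 1.} Crude bounds. Since $2s|n|\le Q_n$, the generator is tridiagonal. On $[0,s_0]$ its off-diagonal part has norm at most $C_{s_0}\Lambda$, and its diagonal part has norm at most $\min\{n_*,2/s\}+O(1)$. The integral of the latter is $O(\log n_*)$. Hence on $[0,s_0]$ the propagator and its inverse are bounded by $e^{C_{s_0}\Lambda}$.

The same argument applies on $[0,S]$ to the transposed system with the weight $e^{|n|}$. For a unit vector $\Xi^S$ supported in $|n|\le1$, it gives $|\Xi_n|\le e^{C_S\Lambda-|n|}$. Since $n_*\ge\Lambda^2$, this proves the last assertion.

\textbf{Step 2.} Symmetrization. Let $c_n=Q_n-s^2$. In the limit system,
\[
\phi_n'=-i\Lambda(\phi_{n-1}+\phi_{n+1})-2b_n-is^2nP_n .
\]
Substituting $P_n$ and using $Q_n\pm2ns^2=c_{n\pm1}$, we find
\[
Q_n\phi_n'=-i\Lambda(c_{n-1}\phi_{n-1}+c_{n+1}\phi_{n+1})-2b_n .
\]
For $s\ge2$ we have $c_0=1-s^2<0$, $c_{\pm1}=1$, and $c_n>0$ for $|n|\ge2$. Put
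\[
p_n=(Q_n|c_n|)^{1/2}\phi_n,\qquad\alpha_n=(|c_n|/Q_n)^{1/2}.
\]
The change of variables $(a,b)\mapsto(p,a)$ and its inverse have norm at most $C_Sn_*^2$. Since $b_n=(a_n-\phi_n)/s$ and $\alpha_n\le s$,
\begin{align*}
p_n'&=-i\Lambda\sum_\pm\alpha_n\alpha_{n\pm1}\operatorname{sgn}(c_{n\pm1})\,p_{n\pm1}+\dots,\\
a_n'&=-i\Lambda(a_{n-1}+a_{n+1})+\dots,
\end{align*}
where the dots are operators of norm $O(1)$ acting on $(p,a)$. Moreover $\alpha_0\alpha_{\pm1}=1+O(s^{-2})$ and $\alpha_{\pm1}\alpha_{\pm2}\le1/s$. The generator therefore has the form
\[
\Lambda\big(\mathcal H+\mathcal S(s)+O(1/s)+O(1/\Lambda)\big).
\]
Here $\mathcal H$ acts on $(p_{-1},p_0,p_1)$ by $(\mathcal Hp)_0=-i(p_{-1}+p_1)$ and $(\mathcal Hp)_{\pm1}=ip_0$. It is Hermitian, with eigenvalues $0$ and $\pm\sqrt2$. The matrix $\mathcal S(s)$ is skew-Hermitian and acts only on the remaining coordinates.

\textbf{Step 3.} Growth. Choose $s_0=s_0(\ve)\ge2$ so that the two error terms have total norm at most $\ve/10$ for $s\ge s_0$ and small $\nu$. On $[s_0,S]$ the norm of $(p,a)$ then grows at a rate at most $(\sqrt2+\ve/10)\Lambda$.

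Let $z_+$ be the component of $(p,a)$ along the eigenvector of $\mathcal H$ with eigenvalue $\sqrt2$. Let $z_-$ be the orthogonal remainder. As long as $|z_-|\le|z_+|$,
\[
|z_+|'\ge(\sqrt2-\ve/5)\Lambda|z_+|,\qquad|z_-|'\le(\ve/5)\Lambda|z_+| .
\]
So this cone is invariant. Take $\zeta=0$ and the solution with $z_+(s_0)=1$ and $z_-(s_0)=0$. Then
\[
|z_+(S)|\ge e^{(\sqrt2-\ve/5)\Lambda(S-s_0)},\qquad|Y(0)|\le e^{C_{s_0}\Lambda}.
\]
Let $Y^0$ be $Y(0)$ normalized. Let $\Xi^S$ be the normalized functional $Y(S)\mapsto z_+(S)$, which involves only $|n|\le1$. Since $e^{\sqrt2\Lambda S}=l^{M/2}$, the first two assertions follow once $S$ is large in terms of $s_0$ and $\ve$.
\end{proof}

\subsection{The data and the test function}
Let $\chi\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$, and write $Y_n^0=(a_n^0,b_n^0)$. With $r=l^{-M-6}$, we define $u^{in}=\operatorname{curl}\mathbf A$, where
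\begin{equation}\label{data}
\mathbf A=\chi(hx)\chi(y)\Big(2\epsilon\sin x\,e_2+r\re\sum_{|n|\le n_*}\frac{(b_n^0,-la_n^0,0)}{il}\,e^{inx+ilz}\Big).
\end{equation}
Its average in $z$ is $W^{in}e_3$, with $W^{in}=2\epsilon\,\pa_x(\chi(hx)\sin x)\chi(y)$. On the set $|hx|,|y|\le1/2$,
\begin{equation}\label{core}
u^{in}=W^0|_{t=0}\,e_3+r\re\sum_nw_n^0e^{inx+ilz},
\end{equation}
where $w_n^0$ is the divergence-free vector associated with $Y_n^0$ at $\zeta=0$ and $t=0$. The size of the data is
\begin{equation}\label{size}
\sum_{i\le M}\|\pa_y^iu^{in}\|_{X^M}\lesssim\epsilon h^{-1}+rl^{M+3}=o(\nu^\gamma).
\end{equation}

Let $\cL^T$ be the formal transpose of $\cL$, and let $\mathcal K(t)=\{|hX|\le\frac14,\ |y|\le\frac14\}$.

\begin{lemma}\label{Ltest}
There are smooth $\varphi$ and $\Pi$ on $[0,T]\times\Omega$, supported in $\mathcal K(t)$, with $\na\cdot\varphi=0$ and
\begin{gather}
\|\cL^T\varphi-\na\Pi\|_{L^2}\le l^{-3M},\qquad\|\na\varphi\|_{L^\infty}\le l^CG,\qquad\|\varphi(T)\|_{L^2}\le l^C,\label{t1}\\
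\Big|\int_\Omega\big(u^{in}-W^0|_{t=0}\,e_3\big)\cdot\varphi(0)\Big|\ge l^{-6}G^{-1}.\label{t2}
\end{gather}
\end{lemma}
\begin{proof}
Let $\varphi_n(t,\zeta)$ be the projection of $(\Xi_{n,1}/l,\Xi_{n,2},0)$ along $K_n$ onto $\{v:K_n\cdot v=0\}$. Since $|K_n\cdot K_n|\approx|K_n|^2$, it is holomorphic in $\zeta$ and $|\varphi_n|\lesssim|\Xi_n|$. For every solution of \eqref{gal}, the sum $\sum\varphi_n\cdot w_n=\Xi\cdot Y$ is constant in time.

Let $\Phi=\sum\varphi_n\mathsf e_n^{-1}$. The value of $w$ at any one time is arbitrary, subject to the constraint. Differentiating the constant sum therefore shows that the $n$-th coefficient of $\cL^T\Phi$ is parallel to $K_n$ for $|n|\le n_*$. Thus
\begin{equation}\label{adj}
\na\cdot\Phi=0,\qquad\cL^T\Phi=\na\sum_{|n|\le n_*}\pi_n\mathsf e_n^{-1}+\big(\text{the two modes }|n|=n_*+1\big).
\end{equation}
By Lemma \ref{Lmodel}, the last two coefficients are $O(\nu^\infty)$. The functions $\varphi_n$, $\pa_t\varphi_n$ and $\pi_n$ are bounded by $l^CG$.

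We now localize. Take $g_0\in C_c^\infty(-\frac14,\frac14)$ with $\int g_0=1$, and put $g=g_0(hX)g_0(y)$. In the variables $(X,y)$, let $\mathsf D=(i\pa_X,il^{-1}\pa_y)$. Then $\mathsf D^\alpha g=O(h^{|\alpha|})$. Let $\varphi_n^J$ be the Taylor polynomial of $\varphi_n$ of degree $J$ at $\zeta=0$. Define
\[
\varphi^\flat=\sum_{|n|\le n_*}e^{-inX-ilz}\,\varphi_n^J(t,\mathsf D)g ,
\]
and define $\Pi$ from the $\pi_n$ in the same way.

By Cauchy's estimates, a Taylor coefficient of order $|\alpha|$ is at most $l^CGh^{-|\alpha|/2}$. Written in terms of $\varphi_n$ and $\pi_n$, the equations \eqref{adj} have coefficients that are polynomials of degree at most two in $\zeta$. After Taylor truncation, their only errors are the two extreme modes and monomials of degree $J+1$ and $J+2$. Hence $\na\cdot\varphi^\flat$ and $\cL^T\varphi^\flat-\na\Pi$ are $O(l^CGh^{J/2})+O(\nu^\infty)$. The same bound holds for $\pa_t\na\cdot\varphi^\flat$ and for two spatial derivatives of $\na\cdot\varphi^\flat$.

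Put $\varphi=\varphi^\flat+(il)^{-1}(\na\cdot\varphi^\flat)e_3$. This field is divergence free. For $J$ large in terms of $M$ and $\delta$, we obtain \eqref{t1}. For the last bound there we use $|\Xi(S,\zeta)|=1$.

To prove \eqref{t2}, insert \eqref{core}. Products of modes $n\ne n'$ contribute $O(\nu^\infty)$, because $\hat g_0((n-n')/h)=O(\nu^\infty)$. For $n=n'$, all terms containing a derivative of $g$ integrate to zero. Up to the negligible correction $\varphi-\varphi^\flat$, the integral is therefore
\[
\pi rh^{-1}\,\Xi(0,0)\cdot Y^0+O(\nu^\infty).
\]
Since $rl^{(1-\ve)M/2}=l^{-6}G^{-1}$, Lemma \ref{Lmodel} gives \eqref{t2}.
\end{proof}

\subsection{The proof for $\G=\T$}\label{S43}
Suppose that a solution $u$ with the data \eqref{data} has finite energy and dissipation and satisfies $\|u(t)\|_{Z^j}\le1$ on $[0,T]$. Being bounded, it is unique, and hence $2\pi/l$-periodic in $z$. Let $\bar u$ be its average in $z$ and $u_{\ne}=u-\bar u$. Then
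\begin{equation}\label{neq}
\|u_{\ne}\|_{L^\infty}+\|u_{\ne}\|_{L^\infty_zL^2_{x,y}}\le l^{C-j}.
\end{equation}

\textbf{Step 1.} The averaged flow. Let $v$ solve the two-dimensional linearized problem with zero data and force $\na\cdot\mathsf G$. We claim that for $t\le T$,
\begin{equation}\label{2d}
\|v\|_{L^\infty(0,t;L^2)}+\|\na v\|_{L^2(0,t;L^2)}\le\nu^{-C}\|\mathsf G\|_{L^2(0,t;L^2)}.
\end{equation}
Let $v^1$ solve the same problem with the term $+v^1$ added on the left. The energy inequality bounds $v^1$ in $L^2H_0^1$ by $C\nu^{-1}\|\mathsf G\|_{L^2L^2}$. The difference $v-v^1$ has force $v^1\in L^2_{t,x}H^1_y$, which we cut off after time $t$. Estimate \eqref{res1} at spanwise frequency zero and Plancherel's formula bound $v-v^1$ in $L^2L^2$. The energy inequality for $v$ then gives \eqref{2d}.

The field $v=(\bar u_1,\bar u_2)$ has zero data. Its force is the divergence of $-v\otimes v$ and of a stress quadratic in $u_{\ne}$. By \eqref{neq} and Ladyzhenskaya's inequality, the left side $e(t)$ of \eqref{2d} satisfies $e\le l^C(e^2+l^{-2j})$. For large $j$, continuity gives $e(T)\le l^{C-2j}$.

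Let $W$ solve $\pa_tW+y\pa_xW=\nu\De W$ with Dirichlet conditions and data $W^{in}$. The equation for $\bar u_3-W$ has zero data and a force equal to the divergence of
\[
-v\bar u_3-\overline{(u_{\ne,1},u_{\ne,2})u_{\ne,3}} .
\]
Since $|\bar u_3|\le1$, the energy inequality gives $\|\bar u_3-W\|_{L^\infty L^2}\le l^{C-2j}$.

Finally, $W-W^0=O(\nu^\infty)$ on $\mathcal K(t)$. To see this, represent both functions by the Feynman--Kac formula. A backward path from a point of $\mathcal K(t)$ contributes to the difference only if $y$ moves by at least $1/4$ or $X$ moves by at least $1/(4h)$. These displacements are Gaussian, with variances $O(\nu T)$ and $O(\nu T^3)=O(h^3)$. The probability is therefore $O(\nu^\infty)$.

Altogether, $w=u-W^0e_3$ satisfies
\begin{equation}\label{wsmall}
\|w(t)\|_{L^2(\mathcal K(t))}\le l^{C-j},\qquad0\le t\le T .
\end{equation}

\textbf{Step 2.} The contradiction. In $\Omega$ we have $\cL w+\na\cdot(w\otimes w)+\na P=0$. Testing with $\varphi$ gives
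\[
\frac d{dt}\int w\cdot\varphi=-\int w\cdot(\cL^T\varphi-\na\Pi)+\int w\otimes w:\na\varphi .
\]
We integrate over $[0,T]$ and use Lemma \ref{Ltest} and \eqref{wsmall}. The result is
\[
l^{-6}G^{-1}\le l^C\big(l^{-j}+Gl^{-2j}+l^{-3M}\big).
\]
Since $j\ge M/2+\ve M-1$, we have $Gl^{-j}\le l^{1-\ve M/2}$. Multiplying by $G$ gives $1\le l^{C-\ve M/2}$. This is false when $M\ge M_0(\theta)$. Together with \eqref{size}, this proves Theorem \ref{T2} for $\G=\T$.

\subsection{The proof for $\G=\R$}
Fix a small $\nu$. In this subsection constants may depend on $\nu$, but not on $R$. Let
\[
u^{in,R}=\operatorname{curl}\big(\chi(z/R)\mathbf A\big)\in C_c^\infty(\Omega).
\]
The Fourier transform of $\chi(z/R)$ has fixed $L^1$ norm and concentrates at $0$ as $R\to\infty$. So \eqref{size} holds for $u^{in,R}$ when $R$ is large. Suppose that, along a sequence $R\to\infty$, there are Leray--Hopf solutions with $\|u^R(t)\|_{Z^j}\le1$ on $[0,T]$.

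Let $\mathsf d^R=u^R(\cdot,z+2\pi/l)-u^R$. Initially $\|\mathsf d^R\|_{L^2}^2\le C/R$. Since $|u^R|\le1$, the energy inequalities for $u^R$ and $\mathsf d^R$ give
\[
\|\na u^R\|_{L^2L^2}^2\le CR,\qquad\|\mathsf d^R\|_{L^\infty L^2}^2+\|\na\mathsf d^R\|_{L^2L^2}^2\le C/R .
\]
By the first bound, some period cell in $|z|\le R/4$ has dissipation at most $C$. We translate it to the origin by a multiple of $2\pi/l$. By the second bound, $\na u^R$ is then bounded in $L^2L^2$ on every set $|z|\le R_0$. On each such set the data agree with \eqref{data} for large $R$.

For divergence-free $\phi\in C_c^\infty(\Omega)$, the functions $t\mapsto\int u^R\cdot\phi$ are uniformly Lipschitz. Along a subsequence they converge for every $\phi$ and $t$. Two weak-$*$ limit points of $u^R(t)$ then differ by the bounded gradient of a harmonic function with Neumann boundary conditions. By even reflection and Liouville's theorem, this gradient is constant. It vanishes because of the bound in $L^\infty_zL^2_{x,y}$. Thus $u^R(t)\rightharpoonup u(t)$ for every $t$. The local $L^2H^1$ bound upgrades this to strong convergence in $L^2_{\rm loc}([0,T]\times\overline\Omega)$.

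The limit $u$ is $2\pi/l$-periodic in $z$ and solves \eqref{pert} with the data \eqref{data}. It has finite dissipation per period and satisfies $\|u(t)\|_{Z^j}\le1$. The pressure gradient is periodic, so $P(\cdot,z+2\pi/l)-P$ depends only on $t$. This difference vanishes, because all other terms in the averaged equation for $u_3$ decay in $x$ in the sense of distributions. Hence $u$ is a solution of the kind excluded in Section \ref{S43}. This contradiction completes the proof of Theorem \ref{T2}. \qed

\appendix
\section{Some basic estimates}
Consider the eigenvalue problem
\begin{equation}\label{eig}
(-\De_\eta+i\beta y+\lambda)\De_\eta\psi=0,\qquad\psi\in H_0^2(I),
\end{equation}
and the integrated Airy function $A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\operatorname{Ai}(t)\,dt$.

\begin{lemma}[Romanov \cite{Ro}]\label{LR}
{\rm(i)} If $\eta>0$, $\beta\in\R$ and $\re\lambda\ge0$, then \eqref{eig} has only the zero solution.

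{\rm(ii)} For $\im\zeta\le0$, we have $A_0(\zeta)\ne0$ and $\re\big(A_0'(\zeta)/A_0(\zeta)\big)\le-1/3$.
\end{lemma}
Part (i) is the spectral stability of Couette flow at wave number $\eta$ and Reynolds number $|\beta|/\eta$. Part (ii) is \cite[Lemma 2]{Ro}, in the form recorded in \cite{CLWZ} and in \cite[Lemma 9.8 of the arXiv version]{CWZp}. It implies
\begin{equation}\label{mono}
|A_0(\zeta+Y)|\le e^{-Y/3}|A_0(\zeta)|,\qquad Y\ge0,\quad\im\zeta\le0 .
\end{equation}

We also need the limit case $\eta=0$. The proof combines an energy bound for small $\beta$ with \eqref{mono} for large $\beta$, in the spirit of \cite{Ro,CLM2}.

\begin{lemma}\label{Llong}
Lemma \ref{LR}{\rm(i)} also holds for $\eta=0$.
\end{lemma}
\begin{proof}
Let $\psi\ne0$ be a solution. By reflection we may assume $\beta\ge0$. Testing with $\bar\psi$ and taking real parts gives $\|\psi''\|_2^2\le\beta|\int\psi'\bar\psi|$. Let $\psi_e$ and $\psi_o$ be the even and odd parts of $\psi$. Both $\psi_e'$ and $\psi_o$ vanish at $0$ and $\pm1$. Hence $\|\psi_e''\|_2\ge\pi\|\psi_e'\|_2$ and $\|\psi_o''\|_2\ge\pi^2\|\psi_o\|_2$. It follows that
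\[
\Big|\int\psi'\bar\psi\Big|\le2\|\psi_e'\|_2\|\psi_o\|_2\le\pi^{-3}\|\psi''\|_2^2 .
\]
Therefore $\beta\ge\pi^3$, and $\varrho:=\beta^{1/3}/3>1$.

Let $A_\lambda(y)$ be $A_0(\beta^{1/3}y-i\lambda\beta^{-2/3})$ divided by its value at $y=-1$. Put $B_\lambda(y)=\overline{A_{\bar\lambda}(-y)}$. The derivatives of $A_\lambda$ and $B_\lambda$ are multiples of $\operatorname{Ai}(e^{i\pi/6}\zeta)$ and $\operatorname{Ai}(e^{5i\pi/6}\zeta)$, with $\zeta=\beta^{1/3}y-i\lambda\beta^{-2/3}$. They form a basis of solutions of $w''=(i\beta y+\lambda)w$. So $\psi'$ differs by a constant from $f=aA_\lambda+bB_\lambda$, with $(a,b)\ne0$. The boundary conditions give $f(1)=f(-1)=\frac12\int f$.

By \eqref{mono}, $|A_\lambda|\le e^{-\varrho(1+y)}$ and $|B_\lambda|\le e^{-\varrho(1-y)}$. If $|a|\ge|b|$, then
\[
|a|(1-e^{-2\varrho})\le|f(-1)|=\frac12\Big|\int f\Big|\le|a|\frac{1-e^{-2\varrho}}\varrho ,
\]
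which is impossible. If $|b|\ge|a|$, we argue in the same way at $y=1$.
\end{proof}

\begin{lemma}\label{Lhalf}
Let $a\ge0$ and $b_0,b\in\R$. If $W$ is an exponentially decaying solution of $W''=(a^2+ib_0+ibY)W$ on $[0,\infty)$ with $W(0)=1$, then $\int_0^\infty We^{-aY}dY\ne0$.
\end{lemma}
\begin{proof}
If $b=0$, then $W=e^{-\varkappa Y}$ with $\re\varkappa>0$, and the integral is $(\varkappa+a)^{-1}$. Otherwise we may assume $b>0$, by conjugation. Then $A(Y)=\int_Y^\infty W$ is a nonzero multiple of $A_0\big(b^{1/3}Y+b^{-2/3}(b_0-ia^2)\big)$. By \eqref{mono},
\[
\Big|\int_0^\infty We^{-aY}dY\Big|=\Big|A(0)-a\int_0^\infty Ae^{-aY}dY\Big|\ge|A(0)|\Big(1-\frac a{a+b^{1/3}/3}\Big)>0.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lint}
{\rm(i)} In the notation of Section \ref{S2},
\[
\int_Ie^{-N|y-y'|}\Big(\frac1{Lm^2(y')}+\frac{\mu^2}{m^4(y')}\Big)dy'\lesssim\frac1{Nn^2(y)} .
\]
{\rm(ii)} If $d',d''\ge\nu$ and $D=d'+d''+|s|$, then
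\[
\int_\R\frac{ds'}{(d'+|s'|)(d''+|s-s'|)}\lesssim\frac{\log(2+D/\nu)}D .
\]
\end{lemma}
\begin{proof}
(i) Where $n^2(y')\le2m^2(y')$, the bracket is $\lesssim n^{-2}(y')$, and \eqref{slow} gives the bound. The remaining set is empty unless $\mu>2N$, and on it $|\sigma|<\mu^3/N$. There $e^{-N|y-y'|}n^2(y)\lesssim\mu^3/N$ by \eqref{slow}. Since $|\beta|\ge\mu^3/2$, the integral of the bracket over that set is
\[
\lesssim\mu^{-3}\int_0^{\mu^3/N}\Big(\frac1{L(\mu^2+\sigma)}+\frac{\mu^2}{(\mu^2+\sigma)^2}\Big)d\sigma\lesssim\mu^{-3}.
\]
(ii) The two factors in the denominator add up to at least $D$, so one of them is at least $D/2$. On $|s'|\le2D$ we integrate the other one. On $|s'|\ge2D$ the integrand is at most $2/|s'|^2$.
\end{proof}

\end{document}
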